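\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Orb}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\fZ}{\mathfrak{Z}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\fV}{\mathfrak{V}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Sp}{\mathbf{Sp}}
\newcommand{\Map}{\mathbf{Map}}
\newcommand{\Mdf}{\mathbf{Mdf}}
\newcommand{\Res}{\mathbf{Res}}
\newcommand{\Quo}{\mathbf{Quo}}
\newcommand{\RD}{\mathsf{R}}
\newcommand{\LD}{\mathsf{L}}
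\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\cone}{cone}

\title{Moduli of algebraic spaces without polarizations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that the generically finite maps from proper algebraic spaces to a fixed separated target form an algebraic stack. The simultaneous resolutions of a family form an algebraic space in every dimension, as Artin showed for surfaces. So do the quotients of a proper space. The stack of all proper spaces is algebraic near each Gorenstein minimal variety of general type, in mixed characteristic too. The proofs combine Hall's coherence theorem for Ext-functors with algebraization criteria that need no ample line bundle.
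\end{abstract}
\maketitle

\section*{Introduction}
By a \emph{proper family} we mean a proper, flat and finitely presented algebraic space $Y\to T$. Proper families form a stack $\Sp$, which satisfies all but one of Artin's axioms: formal deformations need not be algebraizable. The usual remedy is to equip $Y$ with an ample line bundle, or with a finite map to a fixed space. We begin by showing that such conditions are needed only at the associated points of the fibres. An open subspace $U\subseteq Y$ is \emph{fibrewise dense} if $U_t$ is schematically dense in $Y_t$ for every $t\in T$.

\begin{mainthm}\label{thm:maps}
Let $X$ be a separated algebraic space of finite presentation over a scheme $S$. Consider pairs $(Y,g)$, where $Y\to T$ is a proper family and $g\colon Y\to X_T$ is a $T$-morphism. The following are algebraic stacks, locally of finite presentation over $S$.
\begin{enumerate}
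\item The stack $\Map^{0}_{X/S}$ of pairs for which the quasi-finite locus of $g$ is fibrewise dense.
\item For either sign, the stack $\Map^{\pm}_{X/S}$ of pairs for which $Y\to T$ is Gorenstein and the union of the fibres of $g$ on which $\omega_{Y/T}^{\pm1}$ is ample is fibrewise dense.
\end{enumerate}
\end{mainthm}

The pairs with $g$ finite form the Hilbert stack of $X$, which is open in $\Map^0_{X/S}$. In Theorem \ref{thm:maps} the map $g$ may contract subvarieties, and $Y$ need not be projective, even over $X$. For fibrations of smooth varieties in curves, the only case left out is genus one, and there the conclusion is false (Example \ref{ex:k3}).

Artin \cite{ArtRes} proved that the simultaneous resolutions of a family of normal surfaces form an algebraic space. We extend this to every dimension and to non-isolated singularities. Let $X\to S$ be flat. A \emph{family of modifications} of $X$ over an $S$-scheme $T$ is a proper and finitely presented morphism $g\colon Y\to X_T$, with $Y$ flat over $T$, satisfying the following condition. There is an open $V\subseteq X_T$, with complement proper over $T$, such that $g$ is an isomorphism over $V$ and both $V$ and $g^{-1}(V)$ are fibrewise dense.

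\begin{mainthm}\label{thm:res}
Let $X$ be a flat, separated algebraic space of finite presentation over a scheme $S$. The functor $\Mdf_{X/S}$ of families of modifications of $X$ is an algebraic space, locally of finite presentation over $S$. If the non-smooth locus of $X\to S$ is proper over $S$, then the families with $Y\to T$ smooth form an open subspace $\Res_{X/S}$.
\end{mainthm}

The Hilbert functor parameterizes the subobjects of a space. Its dual is also representable.

\begin{mainthm}\label{thm:quo}
Let $X\to S$ be a proper family. Let $\Quo_{X/S}(T)$ be the set of isomorphism classes of $T$-morphisms $g\colon X_T\to Y$, where $Y\to T$ is a proper family and $\Orb_{Y_t}\to (g_t)_*\Orb_{X_t}$ is injective for all $t\in T$. Then $\Quo_{X/S}$ is an algebraic space, locally of finite presentation over $S$.
\end{mainthm}

Thus the fibrations, birational contractions, pinchings and finite quotients of the fibres of $X$ are the points of one algebraic space.

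We next return to $\Sp$ itself. A line bundle $L$ on a proper algebraic space of dimension $n$ over a field will be called \emph{stably big} if
\[
\limsup_{m\to\infty}\ \frac{h^0(L^m)-h^1(L^m)}{m^n}>0 .
\]
A nef and big line bundle is stably big, because $h^1(L^m)=O(m^{n-1})$ when $L$ is nef \cite[VI.2.15]{Kol}.

\begin{mainthm}\label{thm:minimal}
Let $S$ be an excellent scheme and let $k$ be a field of finite type over $S$. Let $Y_0$ be a proper, geometrically integral, Gorenstein algebraic space over $k$ such that $\omega_{Y_0}$ or $\omega_{Y_0}^{-1}$ is stably big. Then $Y_0$ lies in an open substack of $\Sp_S$ that is algebraic and locally of finite type over $S$.

The same holds for every proper integral $Y_0'$ that has a birational morphism $\rho\colon Y_0'\to Y_0$ with $\rho_*\Orb_{Y_0'}=\Orb_{Y_0}$ and $R^1\rho_*\Orb_{Y_0'}=0$.
\end{mainthm}

For example, $S$ may be $\spec\Z$, or the spectrum of the Witt vectors of a perfect field. No canonical model is assumed to exist. We do not know whether, in mixed characteristic, the conclusion holds for every smooth projective variety of general type.

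In all four theorems, openness of versality follows from Hall's coherence theorem \cite{HallCBC}. What remains is effectivity, which the next result supplies. The terminology is explained in \S\ref{sec:formal}.

\begin{mainthm}\label{thm:alg}
Let $\fY$ be a proper formal algebraic space over a complete local noetherian ring $A$. Each of the following conditions implies that $\fY$ is algebraizable.
\begin{enumerate}
\item There is a dominant morphism $\fX\to\fY$ with $\fX$ algebraizable.
\item There are a morphism $g\colon\fY\to\fX$ with $\fX$ algebraizable and a dense open $\fU\subseteq\fY$ such that either
\begin{enumerate}
\item $g$ is quasi-finite on $\fU$, or
\item $\fU=g^{-1}(\fV)$ for an open $\fV\subseteq\fX$, and some line bundle on $\fY$ is relatively ample over $\fV$.
\end{enumerate}
\item $\fY$ is flat over $A$, its special fibre is geometrically integral, and some line bundle on $\fY$ is stably big on the special fibre.
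\end{enumerate}
\end{mainthm}

\subsection*{Relation with other work}
The Hilbert stack goes back to Artin \cite{ArtVersal}. It was developed by Lieblich \cite{Lie}, Alexeev--Knutson \cite{AK} and Hall--Rydh \cite{HR}. The last of these allows stacks and non-separated targets, which we do not. In all of them the map is quasi-finite everywhere. Starr \cite{Starr} studied Artin's axioms for $\Sp$ and for its polarized variants. A local precursor of Theorem \ref{thm:quo} is Ishii's moduli scheme of subrings \cite{Ish}.

The work closest to Theorem \ref{thm:alg} is McQuillan's \cite{McQ}, and his flattening theorem for formal spaces is an essential input here. He also shows that algebraizability depends only on the reduction. He proves an algebraization criterion as well, in terms of rank one sheaves that become nef on a modification \cite[Thm.~1.4]{McQ}. That criterion covers the nef and big case of Theorem \ref{thm:alg}(3).

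Our deduction of parts (1) and (2) from flattening follows the pattern of Artin's proof that Moishezon spaces are algebraic \cite[\S7]{ArtII}; see \cite{Con} for the rigid analytic version. We claim no novelty for that method. The use of $h^0-h^1$ in part (3) is borrowed from the solutions of the Grauert--Riemenschneider conjecture by Siu \cite{Siu} and Demailly \cite{Dem}. To our knowledge, Theorems \ref{thm:maps}--\ref{thm:minimal} are new, as is Theorem \ref{thm:alg}(3) without nefness.

\subsection*{Assumptions, conventions, and notations}
Algebraic spaces and stacks are as in \cite{SP}, so no separation axiom is implied. Five-character references to the Stacks Project are to tags. We write $L_{Y/T}$ for the cotangent complex, and $V(I)$ for the closed subspace defined by an ideal $I$.

\tableofcontents

\section{Formal algebraic spaces}\label{sec:formal}
In \S\S\ref{sec:formal}--\ref{sec:ascent} we fix a complete local noetherian ring $(A,\m)$ and put $A_n=A/\m^{n+1}$.

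A \emph{formal space} $\fY$ is a sequence of proper algebraic spaces $Y_n$ over $A_n$, with isomorphisms $Y_{n+1}\otimes A_n\cong Y_n$. Morphisms, flatness, finiteness and fibre products are defined level by level. The open subspaces of $\fY$ are those of $Y_0$. A proper algebraic space $Y$ over $A$ has a completion $\widehat Y$, and formal spaces of this form are \emph{algebraizable}.

By Grothendieck's existence theorem \cite[Tags 08BE, 0A4Z]{SP}, completion is fully faithful on proper spaces and is an equivalence on their coherent sheaves. So closed subspaces, finite covers, blow-ups and projective bundles $\PP(F)$ of algebraizable spaces are algebraizable.

The structure sheaf $\Orb_\fY=\varprojlim\Orb_{Y_n}$ lives on the \'etale site of $Y_0$. Its ring of sections $C$ over an affine scheme \'etale over $Y_0$ is a \emph{chart}. A chart is a quotient of a restricted power series ring $A\langle x_1,\dots,x_r\rangle$, hence is excellent \cite{KS}. A restriction map between charts is flat and induces finite \'etale maps on the complete local rings at maximal ideals. It is therefore regular. In particular, the nilradical of $\Orb_\fY$ is coherent.

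Direct images of coherent sheaves under morphisms of formal spaces are coherent, as the proof of \cite[III.3.4.2]{EGA} applies unchanged. The \emph{image} of $g\colon\fX\to\fY$ is the closed subspace defined by $\ker(\Orb_\fY\to g_*\Orb_\fX)$. We call $g$ \emph{dominant} if this kernel is nilpotent.

For a coherent ideal $I$, the blow-up $\pi\colon\Bl_I\fY\to\fY$ is given over a chart $C$ by the completion of $\Bl_I\spec C$. Let $J$ be a coherent ideal on $\Bl_I\fY$. Applying Serre's theorems on finitely many charts, we find that for $j\gg0$
\begin{equation}\label{eq:serre}
K=\pi_*(I^jJ)\ \text{ is a coherent ideal contained in } I^j, \text{ and it generates } I^jJ .
\end{equation}
Hence $\Bl_J\Bl_I\fY=\Bl_{IK}\fY$.

A nonempty formal space is \emph{integral} if the product of any two nonzero coherent ideals is nonzero. Such a space is reduced and connected, and each nonzero coherent ideal on it has zero annihilator.

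Coherent ideals satisfy the ascending chain condition. So, as for noetherian rings, $\fY$ has finitely many maximal integral closed subspaces $V(P_i)$, and $\prod P_i$ is nilpotent. These are the \emph{irreducible components} of $\fY$. Their disjoint union dominates $\fY$. An open subspace is \emph{dense} if it meets each of them.

\begin{lem}\label{lem:dense}
Let $\fU\subseteq\fY$ be open. Suppose that $U_0$ is schematically dense in $Y_0$, and that $\fY$ is flat over $A$ near the complement of $\fU$. Then a coherent ideal that vanishes on $\fU$ is zero, and $\fU$ is dense.
\end{lem}
\begin{proof}
Where $Y_n$ is flat, $\Orb_{Y_n}$ is an iterated extension of copies of $\Orb_{Y_0}$. So it has no nonzero sections supported outside $U_0$. This gives the first claim.

If the component $V(P_1)$ misses $\fU$, then a power of $\prod_{i\neq1}P_i$ vanishes on $\fU$, and so is zero. Then $P_i\subseteq P_1$ for some $i\ne1$, a contradiction.
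\end{proof}

\begin{lem}\label{lem:dim}
Let $\fY$ be integral.
\begin{enumerate}
\item The local rings of the charts of $\fY$ at maximal ideals are equidimensional, and all have the same dimension $\dim\fY$.
\item If $I\neq0$ is a coherent ideal, then $\Bl_I\fY$ is integral of dimension $\dim\fY$. It dominates $\fY$, and its exceptional divisor dominates $V(I)$.
\item Let $g\colon\fY\to\fX$ be a morphism with $\fX$ integral. If $g$ is quasi-finite at some point, then $\dim\fY\le\dim\fX$. If $g$ is flat and $\dim\fY\le\dim\fX$, then $g$ is finite.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Write $A$ as a quotient of a complete regular local ring $P$. The ring $P\langle x_1,\dots,x_r\rangle$ is regular, and all its maximal ideals have height $\dim P+r$. So, for a prime $\mathfrak q$ of a chart $C$, the ring $C/\mathfrak q$ has the same dimension at all maximal ideals. By excellence, its complete local rings there are equidimensional.

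It follows that for a restriction map $C\to C'$, each irreducible component of $\spec C'/\mathfrak qC'$ has dimension $\dim C/\mathfrak q$. Thus the intersections of the minimal primes of dimension $d$ in the charts form a coherent ideal $I_d$. The product of the $I_d$ is zero, so one of them is zero.

(2) Since $\Ann I=0$, each map $\Bl_I\spec C\to\spec C$ is birational and surjective. This gives both dominance statements. Suppose that $JJ'=0$ on $\Bl_I\fY$, and form $K$ and $K'$ as in \eqref{eq:serre}. Then $KK'=0$, so $K$ or $K'$ is zero, and hence $J$ or $J'$ is zero. The statement on dimension is the dimension formula for the universally catenary ring $C$.

(3) Let $e(y)$ be the dimension of the fibre of $g$ at a closed point $y\in Y_0$. By (1), we have $\dim\fY\le\dim\fX+e(y)$, with equality if $g$ is flat. Both claims follow.
\end{proof}

We use two results from the literature. The first is the formal flattening theorem.

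\begin{thm}[{McQuillan \cite[Thm.~1.2]{McQ}}]\label{thm:flatten}
Let $\fY\to\fX$ be a morphism of formal spaces with $\fX$ integral. There is a nonzero coherent ideal $I\subseteq\Orb_\fX$ such that $\Bl_{I\Orb_\fY}\fY\to\Bl_I\fX$ is flat.
\end{thm}

McQuillan's hypothesis on the base holds because charts are excellent \cite[Rem.~1.1]{McQ}. He produces a finite sequence of blow-ups with nowhere dense centres, after which the strict transform of $\Orb_\fY$ is flat over the reduced base. Here the base stays reduced by Lemma \ref{lem:dim}(2), and the sequence is a single blow-up by \eqref{eq:serre}.

The second result is Artin's theorem on contractions, over the bases allowed in \cite{SP}. In its statement, completions are taken along arbitrary closed subsets.

\begin{thm}[{\cite[Thm.~3.1]{ArtII}, \cite[Tags 0GH7, 0GIB]{SP}}]\label{thm:contract}
Let $X'$ be a proper algebraic space over $A$, and let $E\subseteq|X'|$ be closed. Let $W$ be a locally noetherian formal algebraic space over $\spec A$ with $W_{\mathrm{red}}$ proper. Let $h\colon X'_{/E}\to W$ be a formal modification.

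Then there are a proper algebraic space $X$, a closed subset $Z\subseteq|X|$, a morphism $f\colon X'\to X$ and an isomorphism $X_{/Z}\cong W$ with the following properties: $f^{-1}(Z)=E$, the morphism $f$ is an isomorphism over $X\smallsetminus Z$, and its completion is $h$. These data are unique up to unique isomorphism.
\end{thm}

Here $X$ is proper because it receives a proper surjection from $X'\amalg W_{\mathrm{red}}$. We need only two facts about formal modifications. The notion is \'etale local on $W$. It includes the completion along $Z$ of any proper morphism that is an isomorphism outside $Z$.

\section{Algebraization: dominant morphisms}\label{sec:descent}
This section proves Theorem \ref{thm:alg}(1). We treat thickenings, blow-ups and flat covers in turn. The first lemma is also proved in \cite{McQ}.

\begin{lem}\label{lem:thick}
Let $I\subseteq\Orb_\fY$ be a nilpotent coherent ideal. If $V(I)$ is algebraizable, then so is $\fY$.
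\end{lem}
\begin{proof}
We may assume that $I^2=0$. Write $V(I)=\widehat Z$ and $I=\widehat F$, and put $F_n=F/\m^{n+1}F$. The sheaf $\Orb_\fY/\m^{n+1}I$ is an $A$-algebra extension of $\Orb_{\widehat Z}$ by $F_n$. Regard it as a sheaf on the \'etale site of $Z$, and pull it back along $\Orb_Z\to\Orb_{\widehat Z}$. This gives compatible extensions $E_n$ of $\Orb_Z$ by $F_n$. By \cite[III.1.2.3]{Ill}, they define an element of $\varprojlim\Ext^1(L_{Z/A},F_n)$.

The complex $\RD\!\Hom(L_{Z/A},F)$ has finitely generated cohomology, so it is derived $\m$-complete. Thus it equals $\RD\varprojlim\RD\!\Hom(L_{Z/A},F_n)$. Our element therefore comes from an extension $E$ of $\Orb_Z$ by $F$. This $E$ is the structure sheaf of a proper algebraic space $Z'$.

The isomorphisms of extensions $E/\m^{n+1}F\cong E_n$ form a torsor under $\Hom(\Omega_{Z/A},F_n)$, which has finite length. So they can be chosen compatibly. In the limit we obtain a map $\Orb_{\widehat{Z'}}\to\Orb_\fY$ of extensions of $\Orb_{\widehat Z}$ by $I$. Such a map is an isomorphism.
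\end{proof}

\begin{lem}\label{lem:blowdown}
Let $I\subseteq\Orb_\fY$ be a coherent ideal. If $\Bl_I\fY$ and $V(I)$ are algebraizable, then so is $\fY$.
\end{lem}
\begin{proof}
By Lemma \ref{lem:thick}, we can write $V(I^r)=\widehat{Z_r}$ for every $r\ge1$. For $r\le s$, the existence theorem shows that $Z_r$ is cut out in $Z_s$ by the $r$th power of the ideal of $Z_1$. So $W=\varinjlim Z_r$ is a noetherian formal algebraic space over $\spec A$. It has an ideal of definition $I_W$ with $Z_r=V(I_W^r)$.

Write $\Bl_I\fY=\widehat{X'}$. Let $E\subseteq X'$ algebraize the exceptional divisor, and let $E_r$ be defined by the $r$th power of its ideal. The two proper spaces
\[
E_r\qquad\text{and}\qquad \Proj_{Z_r}\bigoplus_{j\ge0} I_W^j/I_W^{j+r}
\]
both have completion $\Bl_I\fY\times_\fY V(I^r)$. Hence they are isomorphic, compatibly in $r$. Thus $X'_{/E}$ is the blow-up of $W$ along $I_W$.

Over an affine formal scheme $\operatorname{Spf}B$ \'etale over $W$, this blow-up is the completion of $\Bl_{I_W}\spec B\to\spec B$. It is therefore a formal modification. Let $X'\to X$ be the contraction given by Theorem \ref{thm:contract}.

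Fix $n$, and consider the proper morphisms $X'\otimes A_n\to X\otimes A_n$ and $X'\otimes A_n\to Y_n$. Both are isomorphisms outside $Z_1\otimes A_n$. Along that subspace, both have completion $X'_{/E}\otimes A_n\to W\otimes A_n$. The uniqueness in Theorem \ref{thm:contract}, applied over $A_n$, gives compatible isomorphisms $X\otimes A_n\cong Y_n$.
\end{proof}

\begin{lem}\label{lem:flat}
If $\widehat X\to\fY$ is flat and surjective, then $\fY$ is algebraizable.
\end{lem}
\begin{proof}
The closed subspace $\widehat X\times_\fY\widehat X$ of $\widehat X\times\widehat X$ is the completion of a closed equivalence relation $R\subseteq X\times_AX$. The projections $R\to X$ are flat along the special fibre, by the local criterion. They are then flat everywhere, because $R$ is proper.

So $X/R$ is an algebraic space \cite[Tag 04S6]{SP}. It is proper, since $X$ is proper and $R$ is closed. Its formation commutes with base change, so its completion is $\fY$.
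\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:alg}(1)]
Let $g\colon\fX\to\fY$ be dominant, with $\fX$ algebraizable and $\fY$ nonempty. By noetherian induction, we may assume the result for every closed subspace $\fZ\subsetneq\fY$ that is dominated by some algebraizable space. The reduction of $\fY$ is dominated by its inverse image in $\fX$. By Lemma \ref{lem:thick}, we may thus assume that $\fY$ is reduced. Then $\Orb_\fY\to g_*\Orb_\fX$ is injective.

Suppose that $\fY$ is not integral. Then there are nonzero coherent ideals $I$ and $J$ with $I=\Ann J$ and $J=\Ann I$. If a coherent ideal $K$ satisfies $K\Orb_\fX\subseteq I\Orb_\fX$, then $KJ\Orb_\fX=0$. Hence $KJ=0$ and $K\subseteq I$. So $V(I)$ is dominated by its inverse image, and is algebraizable. The same goes for $V(J)$. Since $\Bl_I\fY$ is the blow-up of $V(J)$ along $I$, Lemma \ref{lem:blowdown} applies.

Now suppose that $\fY$ is integral. By Theorem \ref{thm:flatten}, there is $I\ne0$ such that $\Bl_{I\Orb_\fX}\fX\to\Bl_I\fY$ is flat. The source is algebraizable. It is nonempty because $I\Orb_\fX$ is not nilpotent. The target is connected, so this flat and proper morphism is surjective. By Lemma \ref{lem:flat}, the space $\Bl_I\fY$ is algebraizable.

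Its exceptional divisor is then algebraizable too, and dominates $V(I)$. By the inductive hypothesis, $V(I)$ is algebraizable. Lemma \ref{lem:blowdown} completes the proof.
\end{proof}

\section{Algebraization: generic conditions}\label{sec:ascent}
The remaining parts of Theorem \ref{thm:alg} both reduce to the next statement.

\begin{prop}\label{prop:moishezon}
Let $g\colon\fY\to\fX$ be a morphism with $\fY$ integral and $\fX$ algebraizable. Its image $\fZ$ is integral. If $\dim\fZ\ge\dim\fY$, then $\fY$ is algebraizable.
\end{prop}
\begin{proof}
The map $\Orb_\fZ\to g_*\Orb_\fY$ is injective. So nonzero coherent ideals on $\fZ$ generate nonzero ideals on $\fY$, and $\fZ$ is integral. It is also algebraizable.

By Theorem \ref{thm:flatten}, there is a nonzero $I\subseteq\Orb_\fZ$ such that $\Bl_{I\Orb_\fY}\fY\to\Bl_I\fZ$ is flat. By Lemma \ref{lem:dim}(2) and (3), this morphism is finite. Thus its source is algebraizable. The source dominates $\fY$, so Theorem \ref{thm:alg}(1) applies.
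\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:alg}(2)]
By part (1), we may replace $\fY$ with an irreducible component. So $\fY$ is integral and $\fU$ is nonempty. Case (a) now follows from Lemma \ref{lem:dim}(3) and Proposition \ref{prop:moishezon}.

In case (b), let $\cL$ be the line bundle. For suitable $m\gg0$, the map $g^*g_*\cL^m\to\cL^m$ is surjective on $\fU$ and defines an immersion $\fU\to\PP(g_*\cL^m)$ \cite[III.5.2]{EGA}. Its image is $J\cL^m$, for a coherent ideal $J$ that is trivial on $\fU$.

We obtain a morphism $\Bl_J\fY\to\PP(g_*\cL^m)$ that is quasi-finite on $\fU$ and has algebraizable target. By case (a), the space $\Bl_J\fY$ is algebraizable. By part (1), so is $\fY$.
\end{proof}

For part (3) we need a standard fact about graded linear series.

\begin{lem}\label{lem:okounkov}
Let $L$ be a line bundle on a proper, geometrically integral algebraic space of dimension $n$ over a field. Let $W$ be a graded subalgebra of $\bigoplus_m H^0(L^m)$ with $\limsup(\dim W_m)/m^n>0$. Then some $W_m$ contains $n+1$ algebraically independent elements.
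\end{lem}
\begin{proof}
We may take the field to be algebraically closed and, by Chow's lemma, the space to be projective. A flag of subvarieties defines a valuation $\nu$ with values in $\Z^n$. On $W_m\smallsetminus0$ it takes exactly $\dim W_m$ values, all of size $O(m)$ \cite[\S1]{LM}.

By the growth hypothesis, the vectors $(m,\nu(s))$ do not lie in a hyperplane of $\mathbb Q^{n+1}$. Sections with linearly independent vectors are algebraically independent. Raising them to powers gives them a common degree.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:alg}(3)]
Let $\cL$ be the line bundle, and put $n=\dim Y_0$. As $\mathfrak p$ runs over the minimal primes of $A$, the spaces $\fY\otimes A/\mathfrak p$ together dominate $\fY$. By part (1), we may assume that $A$ is a domain. We may also assume that it is not a field.

Choose an injective local homomorphism $A\to V$ to a complete discrete valuation ring, with uniformizer $\varpi$ \cite[II.7.1.7]{EGA}. Let $K\subseteq K'$ be the fraction fields, and let $\fY_V$ be the base change of $\fY$.

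We first show that $\fY$ is integral. Let $C$ be the chart of a nonempty affine open subscheme of $Y_0$. Being flat and complete, $C$ is the completion of a free $A$-module. So $C\to C\widehat\otimes_AV$ is injective. The ring $C\widehat\otimes_AV$ is a domain, since it is flat, $\varpi$-adically separated and a domain modulo $\varpi$. Thus $C$ is a domain, and $\fY$ is integral by Lemma \ref{lem:dense}. By flatness, $\dim\fY=\dim A+n$.

Put $R_m=H^0(\fY,\cL^m)$ and $R_m'=H^0(\fY_V,\cL^m)$. The complex $\RD\Gamma(\fY,\cL^m)$ is perfect, and its formation commutes with base change to $A/\m$ and to $V$ \cite[Tag 0CQG]{SP}. In a minimal free representative, the $i$th term has rank $h^i(Y_0,\cL^m)$. Hence
\[
R_m\otimes_AK'=R'_m\otimes_VK'
\quad\text{and}\quad
\operatorname{rank}R_m'\ \ge\ h^0(Y_0,\cL^m)-h^1(Y_0,\cL^m).
\]

The algebra $\bigoplus R'_m/\varpi R'_m$ embeds in the section ring of the special fibre of $\fY_V$. By Lemma \ref{lem:okounkov}, some $R'_m/\varpi R'_m$ contains $n+1$ algebraically independent elements. Their lifts to $R'_m$ are algebraically independent over $K'$. So the $K$-algebra generated by $R_m$ has dimension at least $n+1$. Therefore $R_m$ contains sections $s_0,\dots,s_n$ that are algebraically independent over $K$.

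Let $J\neq0$ be their base ideal. They define a morphism $\Bl_J\fY\to\widehat{\PP^n_A}$. If its image were a strict closed subspace, the existence theorem would give a nonzero form $F$ over $A$ with $F(s_0,\dots,s_n)=0$. So the image has dimension $\dim A+n$. By Proposition \ref{prop:moishezon}, the space $\Bl_J\fY$ is algebraizable. By part (1), so is $\fY$.
\end{proof}

\section{Coherence of deformation functors}
Let $T$ be an affine scheme. An additive functor from quasicoherent $\Orb_T$-modules to abelian groups is \emph{coherent} if it is the cokernel of a map $\Hom(K_2,-)\to\Hom(K_1,-)$. In a five-term exact sequence of such functors, if the outer four terms are coherent, then so is the middle one \cite[\S3]{HallCBC}. We use the following special cases of two theorems of Hall.

\begin{thm}[{\cite[Thm.~E]{HallCBC}}]\label{thm:coh}
Let $f\colon Y\to T$ be a proper algebraic space over a noetherian affine scheme, not necessarily flat. Let $N$ be a complex on $Y$ with quasicoherent cohomology. Then $I\mapsto\Ext^i(N,\LD f^*I)$ is coherent for every $i$.
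\end{thm}

\begin{thm}[{\cite[Thm.~A]{HallOV}}]\label{thm:crit}
Let $S$ be an excellent scheme. An \'etale stack $\cM$ over $S$ is algebraic and locally of finite presentation if it satisfies the following conditions.
\begin{enumerate}
\item $\cM$ commutes with filtered colimits of rings.
\item $\cM(B\times_CC')\to\cM(B)\times_{\cM(C)}\cM(C')$ is an equivalence whenever $C'\to C$ is surjective with nilpotent kernel.
\item For $T$ affine and locally of finite type over $S$, and $\xi\in\cM(T)$, the functors of infinitesimal automorphisms and of deformations of $\xi$ are coherent. Moreover, there is a natural transformation from $\Ext^1(L_{T/S},-)$ to a coherent functor, whose kernel consists of the extensions of $T$ to which $\xi$ lifts.
\item For $A$ complete local noetherian with residue field of finite type over $S$, the functor $\cM(A)\to\varprojlim\cM(A_n)$ is an equivalence.
\end{enumerate}
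\end{thm}

The conditions on fibres that define our stacks are open, by the next lemma.

\begin{lem}\label{lem:open}
Let $T$ be a noetherian scheme.
\begin{enumerate}
\item Let $Y\to T$ be flat and of finite type, and let $U\subseteq Y$ be open with complement proper over $T$. The set of $t\in T$ for which $U_t$ is schematically dense in $Y_t$ is open. If it is all of $T$, then $U$ is schematically dense in $Y$.
\item Let $g\colon X\to Y$ be a morphism of proper families over $T$. The set of $t\in T$ for which $\Orb_{Y_t}\to(g_t)_*\Orb_{X_t}$ is injective is open. If it is all of $T$, then $\Orb_Y\to g_*\Orb_X$ is injective.
\end{enumerate}
\end{lem}
\begin{proof}
Let $P$ be a complex of finite free $\Orb_Y$-modules. Consider the points of $Y$ at which the restriction of $P$ to the fibre over $T$ is exact in a given degree. They form an open set, on which $P$ itself is exact in that degree \cite[IV.12.3.3]{EGA}.

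For (1), apply this \'etale locally to the map $\Orb_Y\to\Orb_Y^r$ given by equations for $Y\smallsetminus U$. The locus of failure is closed in $Y\smallsetminus U$, so its image in $T$ is closed.

For (2), apply it in degree $-1$ to local free resolutions of $\cone(\Orb_Y\to\RD g_*\Orb_X)$. The formation of this cone commutes with derived restriction to fibres, because $X$ and $Y$ are flat.
\end{proof}

\begin{prop}\label{prop:axioms}
Suppose that $S$ is affine and of finite type over $\Z$. The stacks $\Map^0_{X/S}$, $\Map^\pm_{X/S}$, $\Mdf_{X/S}$ and $\Quo_{X/S}$ satisfy conditions \textup{(1)--(3)} of Theorem \ref{thm:crit}. Objects of the last two have no nontrivial automorphisms.
\end{prop}
\begin{proof}
Flat, finitely presented algebraic spaces and their morphisms satisfy \'etale descent. They descend through filtered colimits of rings, and they glue over the fibre products in condition (2). Properness is compatible with all three operations; see \cite[Tag 0D1D]{SP}.

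The quasi-finite locus of a morphism is open and commutes with base change. The same holds for the Gorenstein locus of a flat family, and for the locus over which a line bundle is relatively ample. For a proper morphism $g$ between flat families, it also holds for the locus over which $g$ is an isomorphism, by the fibrewise criterion for flatness.

With Lemma \ref{lem:open}, this gives condition (1). The conditions on fibres are unaffected by nilpotent thickenings of the base, which gives (2). By (1), the statement on automorphisms can be checked over noetherian bases. There it follows from separatedness and from the last sentence of each part of Lemma \ref{lem:open}.

For condition (3), let $f\colon Y\to T$ be the structure morphism. Let $T'$ be a square-zero extension of $T$ by $I$, with class $e\colon L_{T/S}\to I[1]$. We use the deformation theory of \cite[III.1--2]{Ill}.

\emph{Maps.} A lift of $(Y,g)$ to $T'$ consists of an extension $Y'$ of $Y$ by $f^*I$ over $X$, together with a morphism of extensions $Y'\to T'$ over $S$. Put
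\[
N=\cone(\LD f^*L_{T/S}\to L_{Y/X}).
\]
The obstruction to a lift is the image of $\LD f^*e$ in $\Ext^2(N,f^*I)$. The functors of deformations and of automorphisms are $\Ext^1(N,f^*I)$ and $\Ext^0(N,f^*I)$. All three functors are coherent by Theorem \ref{thm:coh}.

\emph{Modifications.} The same description applies, and $N\simeq L_{Y/X_T}$ because $X$ is flat. But $Y$ need not be proper. Choose an open immersion of $X$ into a proper algebraic space $\overline X$ over $S$ \cite{CLO}.

Let $Z\subseteq X_T$ be the locus over which $g$ is not an isomorphism. It is proper over $T$, so it is closed in $\overline X_T$. Gluing $Y$ to $\overline X_T\smallsetminus Z$ gives a proper, possibly non-flat, space $\overline f\colon\overline Y\to T$. The complex $L_{\overline Y/\overline X_T}$ is supported on $g^{-1}(Z)$, a closed subset of $\overline Y$ contained in $Y$. Hence
\[
\Ext^i_Y(N,f^*I)=\Ext^i_{\overline Y}\bigl(L_{\overline Y/\overline X_T},\LD\overline f{}^*I\bigr).
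\]
This is coherent by Theorem \ref{thm:coh}, which is now needed in the non-flat case.

\emph{Quotients.} Put $Q=\cone(\Orb_Y\to\RD g_*\Orb_{X_T})$. The complex $L_{X_T/S}$ has the pullback of $L_{T/S}$ as a canonical direct summand. Projection onto it induces a map
\[
L_{Y/T}\to Q\otimes^\LD\LD f^*L_{T/S}.
\]
Write $E^i(I)=\Ext^i(L_{Y/T},Q\otimes^\LD f^*I)$. Composing the displayed map with $e$ gives a class in $E^1(I)$. It is the obstruction to extending $Y$ to a flat space over $T'$ under $X_{T'}$. The functors of deformations and of automorphisms are $E^0$ and $E^{-1}$.

By the projection formula, there is a long exact sequence
\[
\cdots\to\Ext^i(L_{Y/T},f^*I)\to\Ext^i(\LD g^*L_{Y/T},g^*f^*I)\to E^i(I)\to\cdots.
\]
Theorem \ref{thm:coh}, applied to $Y$ and to $X_T$, shows that every $E^i$ is coherent.
\end{proof}

\section{Applications}
\subsection{Maps, modifications and quotients}
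Theorems \ref{thm:maps}--\ref{thm:quo} are local on $S$, and the stacks in them commute with base change. By noetherian approximation of $X$, we may assume for the algebraicity statements that $S$ is affine and of finite type over $\Z$.

By Proposition \ref{prop:axioms}, only condition (4) of Theorem \ref{thm:crit} remains. An algebraic stack with trivial automorphism groups is an algebraic space. We keep the compactification $X\subseteq\overline X$ chosen above.

\begin{proof}[Proof of Theorem \ref{thm:maps}]
Full faithfulness follows from the existence theorem. A compatible system of objects over the rings $A_n$ gives a flat formal space $\fY$ with a morphism to the completion of $\overline X_A$. In the case of $\Map^\pm_{X/S}$, the sheaves $\omega^{\pm1}_{Y_n/A_n}$ form a line bundle on $\fY$.

The quasi-finite locus, respectively the relatively ample locus, is dense by Lemma \ref{lem:dense}. By Theorem \ref{thm:alg}(2), we have $\fY=\widehat Y$. The formal morphism algebraizes to $g\colon Y\to\overline X_A$.

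Every nonempty closed subset of $Y$ meets the special fibre. So $g$ factors through $X_A$, and $Y$ is flat over $A$, and also Gorenstein if the $Y_n$ are. By Lemma \ref{lem:open}(1), the density condition holds on all fibres.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:res}]
Consider a compatible system of modifications $Y_n\to X\otimes A_n$. They fail to be isomorphisms over the same proper closed subset $Z_0$. Glue $Y_n$ to $(\overline X\otimes A_n)\smallsetminus Z_0$. This gives a formal space $\overline\fY$ over the completion of $\overline X_A$.

By Lemma \ref{lem:dense}, the complement of the preimage of $Z_0$ is dense in $\overline\fY$. By Theorem \ref{thm:alg}(2), the system therefore comes from a morphism $\overline g\colon\overline Y\to\overline X_A$ of proper spaces.

Let $x$ be a point of the special fibre outside $Z_0$. Then $\overline g$ is finite over a neighbourhood of $x$, and is an isomorphism after completion at $x$. So it is an isomorphism over a neighbourhood of $x$. Hence the closed set $Z$ over which $\overline g$ is not an isomorphism meets the special fibre only in $Z_0$. It follows that $Z\subseteq X_A$.

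Put $Y=\overline g^{-1}(X_A)$. The non-flat locus of $Y$ over $A$ is closed in the proper set $\overline g^{-1}(Z)$ and misses the special fibre. So it is empty. By Lemma \ref{lem:open}(1), the morphism $Y\to X_A$ is a family of modifications. For full faithfulness, extend two families over $A$ to $\overline X_A$ and apply the existence theorem.

Finally, let $S$ be arbitrary, and suppose that the non-smooth locus of $X\to S$ is proper. For any family of modifications, the non-smooth locus of $Y\to T$ is then proper over $T$. The complement of its image is open and represents $T\times_{\Mdf_{X/S}}\Res_{X/S}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:quo}]
Full faithfulness again follows from the existence theorem. A compatible system of quotients gives a morphism $\widehat{X_A}\to\fY$ with $\fY$ flat. By Lemma \ref{lem:open}(2), each $\Orb_{Y_n}$ injects into the direct image of $\Orb_{X\otimes A_n}$. So this morphism is dominant.

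By Theorem \ref{thm:alg}(1), it is the completion of a morphism $X_A\to Y$ with $Y$ proper. As before, $Y$ is flat. By Lemma \ref{lem:open}(2), the injectivity condition holds on all fibres.
\end{proof}

\begin{ex}\label{ex:k3}
A classical example shows that fibres of genus one must be excluded from Theorem \ref{thm:maps}. Let $Y_0\to\PP^1$ be a complex elliptic K3 surface with fibre class $F$. The universal formal deformation of $(Y_0,F)$ has base $\mathbb C[[t_1,\dots,t_{19}]]$. Since $h^1(F)=0$, the map to $\PP^1$ extends to it.

If this deformation were algebraizable, its generic fibre would be a smooth proper surface, hence projective. An ample class would extend to the regular total space, and restrict to a class $H$ on $Y_0$ with $H^2>0$.

The independent classes $c_1(F)$ and $c_1(H)$ would then annihilate a $19$-dimensional subspace of $H^1(T_{Y_0})$. This is impossible, because $H^1(T_{Y_0})$ has dimension $20$ and is dual to $H^1(\Omega_{Y_0})$.
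\end{ex}

\subsection{The stack of all proper spaces}
\begin{proof}[Proof of Theorem \ref{thm:minimal}]
The stack $\Sp_S$ has representable diagonal and is limit preserving. It satisfies the Rim--Schlessinger condition, has finite-dimensional tangent spaces, and satisfies openness of versality \cite[Tag 0D1D]{SP}. In particular, $Y_0$ has a versal formal deformation $\fY$ over a complete local noetherian ring $A$ with residue field $k$.

The relative dualizing sheaves form a line bundle on $\fY$. By Theorem \ref{thm:alg}(3), applied to this line bundle or to its inverse, $\fY$ is algebraizable. Its algebraization is flat over $A$.

Artin's algebraization theorem \cite[Tag 07XH]{SP} now gives a scheme $U$ of finite type over $S$, and a morphism $U\to\Sp_S$ that is versal at a point with fibre $Y_0$. By openness of versality, we may shrink $U$ so that this representable morphism is smooth. Its image is an open substack with smooth atlas $U$.

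For the last assertion, it suffices in the same way to algebraize a flat formal deformation $\fY'$ of $Y'_0$. We blow it down by the standard argument \cite{Wahl}. Since $R^1\rho_*\Orb_{Y_0'}=0$, the functor
\[
M\longmapsto\rho_*(\Orb_{Y'_n}\otimes_{A_n}M)
\]
is exact on finite $A_n$-modules. So the sheaves $\rho_*\Orb_{Y'_n}$ are flat over $A_n$ and compatible with base change. They define a formal deformation $\fY$ of $Y_0$ and a morphism $\fY'\to\fY$.

As above, $\fY$ is algebraizable. By Lemma \ref{lem:dense}, the morphism $\fY'\to\fY$ is quasi-finite on a dense open subspace. Theorem \ref{thm:alg}(2) shows that $\fY'$ is algebraizable.
\end{proof}

\end{document}
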